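\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,enumerate,tikz}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcounter{stepno}
\newcommand{\step}[2]{\par\medskip\refstepcounter{stepno}\label{#1}%
\noindent(\thestepno)\ \emph{#2}\par\medskip}
\newcommand{\cS}{\mathcal S}

\title{Coloring even-hole-free graphs is NP-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How hard is it to color a graph with no induced cycle of even length? These graphs can be recognized in polynomial time, and their chromatic number is less than twice their clique number. Work on induced subgraphs and tree decompositions has also shown that they can be colored optimally in polynomial time when the clique number is bounded. The general case is a long-standing open problem. We settle it by proving that coloring even-hole-free graphs is NP-complete. The problem stays hard when the chromatic number exceeds the clique number by at most one, all holes are longer than any prescribed constant, and the union of two cliques meets every hole. The hard instances have tree decompositions in which each bag is a union of three cliques.
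\end{abstract}

\maketitle

\section{Introduction}

Throughout, graphs are finite and have no loops or parallel edges; when parallel edges are allowed, we speak of multigraphs. A graph \emph{contains} another if it has an induced copy of it. A \emph{hole} is an induced cycle on at least four vertices, and its \emph{length} is its number of vertices. A graph with no hole of even length is \emph{even-hole-free}. The chromatic number and the clique number of $G$ are written $\chi(G)$ and $\omega(G)$.

A \emph{tree decomposition} of $G$ assigns to each node of a tree a subset of $V(G)$, called its \emph{bag}. The two ends of each edge must lie together in a bag, and for each vertex, the nodes whose bags contain it must form a non-empty subtree. The \emph{treewidth} of $G$ is the least $w$ for which there is a tree decomposition with all bags of size at most $w+1$.

Coloring is easy on graphs of small treewidth, and this is one reason to ask which induced subgraphs are forced by large treewidth. Abrishami, Alecu, Chudnovsky, Hajebi, Spirkl and Vu\v{s}kovi\'c answered that question when vertices attach to holes in the simplest possible way.

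\begin{theorem}[\cite{five}]\label{thm:source}
For every $t$ there exists $c$ with the following property. Suppose that $G$ has treewidth more than $c$, and that no vertex has two or more neighbors in a hole not containing it. Then $G$ contains $K_t$, $K_{t,t}$, a subdivision of the $t\times t$ wall, or the line graph of such a subdivision.
\end{theorem}

Their proof takes the graph apart along cutsets that are unions of two cliques. The series of papers to which it belongs began with even-hole-free graphs \cite{one}, and has returned to them many times. For large $t$, these graphs contain none of the last three obstructions in Theorem~\ref{thm:source}, and their decomposition theory \cite{cckv1} closely parallels that of perfect graphs. One may therefore hope for a positive answer to the following question, which is one of the main open problems about the class (see the survey \cite{survey}).

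\begin{question}\label{q:main}
Can the chromatic number of an even-hole-free graph be computed in polynomial time?
\end{question}

There has been a good deal of evidence in its favor. Even-hole-free graphs can be recognized in polynomial time \cite{cckv2}, and they satisfy $\chi\le 2\omega-1$ \cite{bisimplicial}. Polynomial-time coloring algorithms are known for even-hole-free graphs with no diamond \cite{diamond}, no cap \cite{cap}, no pan \cite{pan} or no wheel \cite{thetawheel}, and for rings \cite{rings}. The layered wheels of Sintiari and Trotignon \cite{layered} show that bounding the clique number does not bound the treewidth, but Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl proved the next best thing.

\begin{theorem}[\cite{fifteen}]\label{thm:log}
For every $t$, even-hole-free graphs with $n$ vertices and clique number at most $t$ have treewidth $O(\log n)$. For every fixed $k$, the $k$-colorability of an even-hole-free graph can be tested in polynomial time.
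\end{theorem}

The same authors dispensed with the bound on the clique number for the maximum weight stable set problem. They obtained a quasi-polynomial-time algorithm from tree decompositions whose bags have polylogarithmic stability number \cite{treealpha}.

Our main result is that coloring behaves differently. Unless $\mathrm{P}=\mathrm{NP}$, the answer to Question~\ref{q:main} is negative.

\begin{theorem}\label{thm:main}
It is NP-complete to decide, given an even-hole-free graph $G$ and an integer $k$, whether $G$ is $k$-colorable.
\end{theorem}

We deduce this from a more precise statement. In a \emph{3-CNF formula}, each clause has exactly three occurrences of literals, and each variable occurs in some clause.

\begin{theorem}\label{thm:strong}
Fix an odd integer $\ell\ge1$. Given a 3-CNF formula $\Phi$ with $M$ clauses, one can construct in polynomial time an integer $k=O(M)$ and a graph $G$ with $O(M^2)$ vertices such that:
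\begin{enumerate}[\rm(a)]
\item $\omega(G)=k$; moreover $\chi(G)=k$ if $\Phi$ is satisfiable, and $\chi(G)=k+1$ otherwise;
\item every hole of $G$ has odd length, at least $\ell$ and at most $15\ell$;
\item there are two cliques of $G$ whose union meets every hole, and $G$ has a tree decomposition in which each bag is a union of three cliques.
\end{enumerate}
\end{theorem}

By (c), a single cutset of the kind used in \cite{five} already splits $G$ into chordal pieces, and the tree-independence number \cite{dms} of $G$ is at most three. Coloring was known to be hard for some classes of bounded tree-independence number, such as circular-arc graphs \cite{circular}. Theorem~\ref{thm:strong} shows that excluding even holes as well does not help, so no sharpening of the decompositions in \cite{treealpha} can make the problem tractable. Also, assuming the Exponential Time Hypothesis, satisfiability of $\Phi$ cannot be decided in time $2^{o(M)}$ \cite{ipz}. Under that hypothesis, $k$-colorability of $n$-vertex even-hole-free graphs therefore cannot be decided in time $2^{o(k)}n^{O(1)}$, nor in time $2^{o(\sqrt n)}$.

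Here is a sketch of the argument. The graph $G$ consists of the line graph of a multigraph $\Gamma$ and a clique with one vertex for each color. By a standard device, coloring $G$ amounts to coloring the edges of $\Gamma$ from lists. That problem is polynomial when $\Gamma$ is a tree or an odd cycle with multiple edges, and parallel edges have equal lists \cite{ms,marxcycles}. It is hard for many other classes \cite{marxplanar}. The difficulty for us is that even holes are avoided only by very special lists: for instance, the lists of two edges with a common end must be comparable under inclusion.

Our multigraph is made of many odd cycles through one vertex $o$, with some parallel and pendant edges added. Most colors are linearly ordered, and each edge at $o$ must receive a color above some threshold. So far this is an easy scheduling problem. The key step is a gadget, built on one odd cycle, which forces at least one of its two edges at $o$ to clear a second, higher threshold. These disjunctions make the scheduling problem NP-hard. The gadget passes information around its cycle through two private colors, whose ranges overlap with the parities needed to keep every hole odd. The proof uses no result from the literature other than the NP-completeness of 3-SAT.

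\subsection{Definitions and notation}
We write $[n]=\{1,\dots,n\}$. An \emph{interval} is a non-empty set of consecutive integers. Let $\Gamma$ be a multigraph; multigraphs have no loops. For a vertex $v$, let $\delta(v)$ be the set of edges incident with $v$. A \emph{pendant edge at $v$} joins $v$ to a vertex of degree one, and whenever we add pendant edges, each of them gets its own new end. Paths and cycles of $\Gamma$ need not be induced, their \emph{length} is their number of edges, and cycles have length at least three. The \emph{line graph} $L(\Gamma)$ is the graph on $E(\Gamma)$ in which two edges are adjacent if they have a common end. We identify induced subgraphs of a graph with their vertex sets.

\subsection{Organization of the paper}
Section~\ref{sec:lists} turns list edge-coloring into vertex coloring, and gives a parity condition under which no even hole arises. Section~\ref{sec:intervals} introduces the scheduling problem. In Section~\ref{sec:switches} we build the gadget, and in Section~\ref{sec:flowers} we assemble copies of it. Section~\ref{sec:long} makes the holes long, and Section~\ref{sec:end} proves Theorems~\ref{thm:main} and~\ref{thm:strong}.

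\section{Lists and holes}\label{sec:lists}

A \emph{list system} is a triple $\cS=(\Gamma,K,\Lambda)$, where $\Gamma$ is a multigraph, $K$ is a finite set of \emph{colors}, and $\Lambda(e)\subseteq K$ for each $e\in E(\Gamma)$. We call $\Lambda(e)$ the \emph{list} of $e$. A \emph{coloring} of $\cS$ gives each edge a color from its list, so that edges with a common end receive different colors.

Let $G(\cS)$ be obtained from the disjoint union of $L(\Gamma)$ and a complete graph on $K$ by making $c\in K$ adjacent to $e\in E(\Gamma)$ exactly when $c\notin\Lambda(e)$. In a $|K|$-coloring of $G(\cS)$, each color appears exactly once on $K$, so we may name the colors after the vertices of $K$. This gives:

\begin{lemma}\label{lem:palette}
The graph $G(\cS)$ is $|K|$-colorable if and only if $\cS$ has a coloring.
\end{lemma}

For $c\in K$, let $\Gamma_c$ be the multigraph formed by the edges whose lists contain $c$, together with their ends. The color $c$ is \emph{free} if it belongs to every list. Two colors $c,c'$ are \emph{nested} if one of $E(\Gamma_c),E(\Gamma_{c'})$ is a subset of the other; in particular, a free color is nested with every color. A vertex of $\Gamma$ is a \emph{$c$-border} if it is incident both with an edge of $\Gamma_c$ and with an edge not in $\Gamma_c$. A \emph{border} is a $c$-border for some $c$.

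A \emph{signing} of $\cS$ consists of a map $\pi_c:V(\Gamma_c)\to\mathbb Z/2\mathbb Z$ for each color $c$ that is not free, such that:
\begin{enumerate}[(S1)]
\item $\pi_c$ takes different values on the two ends of each edge of $\Gamma_c$;
\item $\pi_c(v)=0$ for every $c$-border $v$; and
\item if $c,c'$ are not nested, then $\pi_c(v)\ne\pi_{c'}(v)$ for all $v\in V(\Gamma_c)\cap V(\Gamma_{c'})$.
\end{enumerate}

\begin{lemma}\label{lem:holes}
Let $\cS=(\Gamma,K,\Lambda)$ be a list system with a signing, and let $H$ be a hole of $G(\cS)$.
\begin{enumerate}[\rm(i)]
\item If $H\cap K=\emptyset$, then $H$ is the edge set of a cycle of $\Gamma$.
\item If $H\cap K\ne\emptyset$, then $|H|$ is odd. Moreover, for some color $c$ that is not free, $\Gamma_c$ has a path of length $|H|-3$ or $|H|-4$ joining two distinct borders.
\end{enumerate}
\end{lemma}

\begin{proof}
For each two consecutive vertices of $H$ that are both edges of $\Gamma$, choose a common end in $\Gamma$. No vertex of $\Gamma$ is chosen twice, since otherwise three vertices of $H$ would be pairwise adjacent. This gives (i).

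Now suppose that $H$ meets the clique $K$. Then $H\cap K$ is one vertex or two consecutive vertices of $H$, so $H\setminus K$ is an induced path $f_0,f_1,\dots,f_r$ of $L(\Gamma)$ with $r\ge1$. For $i\in[r]$, let $u_i$ be the chosen common end of $f_{i-1}$ and $f_i$. Then $u_1,\dots,u_r$ are the vertices of a path $P$ of $\Gamma$, whose edges are $f_1,\dots,f_{r-1}$. (If $r=1$, then $P$ is a single vertex.)

\step{st:one}{If $|H\cap K|=1$, then {\rm(ii)} holds.}

Let $H\cap K=\{c\}$. Then $|H|=r+2$, and so $r\ge2$. The edges $f_1,\dots,f_{r-1}$ belong to $\Gamma_c$, while $f_0$ and $f_r$ do not. Hence $c$ is not free, $P$ is a path of $\Gamma_c$, and $u_1,u_r$ are distinct $c$-borders. By (S1) and (S2), the length $r-1=|H|-3$ of $P$ is even. Thus (\ref{st:one}) holds.

\medskip
We may therefore assume that $H\cap K=\{c,c'\}$, where $c$ is adjacent to $f_0$ and $c'$ is adjacent to $f_r$. Then $|H|=r+3$, and
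\[
f_0\notin E(\Gamma_c),\quad f_1,\dots,f_r\in E(\Gamma_c),\qquad
f_0,\dots,f_{r-1}\in E(\Gamma_{c'}),\quad f_r\notin E(\Gamma_{c'}).
\]
So $c,c'$ are not nested, and neither is free. The path $P$ lies in both $\Gamma_c$ and $\Gamma_{c'}$, the vertex $u_1$ is a $c$-border, and $u_r$ is a $c'$-border. By (S2) we have $\pi_c(u_1)=0$ and $\pi_{c'}(u_r)=0$, and by (S3) we have $\pi_{c'}(u_1)=1$. Now (S1) implies that the length $r-1=|H|-4$ of $P$ is odd. In particular $u_1\ne u_r$, and (ii) follows.
\end{proof}

\section{Choosing intervals}\label{sec:intervals}

An \emph{interval instance} consists of a positive integer $n$, \emph{capacities} $b_1,\dots,b_n\in\{1,2\}$, and pairs $(I_1,I_1'),\dots,(I_m,I_m')$ of intervals contained in $[n]$. Intervals are always counted with multiplicity. A \emph{solution} is a choice of one interval from each pair such that every $t\in[n]$ belongs to at most $b_t$ of the chosen intervals.

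Hardness results for scheduling problems of this kind go back to Nakajima and Hakimi \cite{nh}. We give a short proof of the version we need.

\begin{lemma}\label{lem:intervals}
Given a 3-CNF formula $\Phi$ with $M$ clauses, one can construct in polynomial time an interval instance with $n+m=O(M)$ that has a solution if and only if $\Phi$ is satisfiable.
\end{lemma}

\begin{proof}
For each variable $z$ and each literal $\lambda\in\{z,\neg z\}$, take a block $S(\lambda)$ of consecutive points of capacity one. The block has one point for each occurrence of $\lambda$, and one spare point, so that it is not empty. For each clause, take a further point of capacity two. For each variable $z$, form the pair $(S(z),S(\neg z))$. For each occurrence of a literal in a clause, form a pair of one-point intervals, namely the point of the occurrence and the point of the clause.

Given a satisfying assignment, choose $S(\lambda)$ for each false literal $\lambda$. For an occurrence of a true literal choose its own point, and for an occurrence of a false literal choose the point of its clause. Each clause has at most two occurrences of false literals, so this is a solution.

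Conversely, given a solution, declare $\lambda$ to be false exactly when $S(\lambda)$ is chosen. The point of a clause is chosen at most twice, so one of its three occurrences, say of $\lambda$, has chosen its own point. That point has capacity one. Hence $S(\lambda)$ is not chosen, and $\lambda$ satisfies the clause.
\end{proof}

\section{Switches}\label{sec:switches}

Let $*,p,q$ be three colors. Let $A,B,A',B'$ be non-empty sets of colors other than these three, with $A\cap B=A'\cap B'=\emptyset$. We define a list system called the \emph{switch} with parameters $(A,B;A',B')$ and \emph{private colors} $p,q$. It is built on a cycle of length $15$, its \emph{rim}, whose vertices in order are
\[
o,\ v_1,\ v_2,\ \dots,\ v_7,\ v_7',\ \dots,\ v_2',\ v_1'
\]
(see Figure~\ref{fig:switch}). The edge $v_7v_7'$ is the \emph{middle edge}, and has list $\{*,p,q\}$. The other edges form two halves.
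\begin{itemize}
\item The \emph{first half} is described by the first three columns of Table~\ref{tab:switch}.
\item The \emph{second half} is described by the same columns, after replacing $v_j,A,B$ by $v_j',A',B'$ and exchanging $p$ with $q$.
\end{itemize}
The edges $x=ov_1$ and $x'=ov_1'$ are the \emph{inputs} of the switch.

\begin{figure}[htb]
\centering
\begin{tikzpicture}[x=1.4cm,y=0.75cm]
\draw (0,0)--(1,1)--(7,1)--(7,-1)--(1,-1)--(0,0);
\draw[line width=2.4pt] (1,1)--(2,1);
\draw[line width=2.4pt] (1,-1)--(2,-1);
\foreach \j in {2,3}{
  \foreach \d in {-0.18,0,0.18}{
    \draw (\j,1)--({\j+\d},1.9);  \fill ({\j+\d},1.9) circle (1.2pt);
    \draw (\j,-1)--({\j+\d},-1.9); \fill ({\j+\d},-1.9) circle (1.2pt);}}
\draw (7,1)--(7,1.9);   \fill (7,1.9) circle (1.2pt);
\draw (7,-1)--(7,-1.9); \fill (7,-1.9) circle (1.2pt);
\foreach \j in {1,...,7}{\fill (\j,1) circle (2.2pt); \fill (\j,-1) circle (2.2pt);}
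\foreach \j in {1,...,6}{\node[below] at (\j,0.95) {$v_{\j}$};
  \node[above] at (\j,-0.95) {$v'_{\j}$};}
\node[right] at (7,1) {$v_7$}; \node[right] at (7,-1) {$v_7'$};
\fill (0,0) circle (2.2pt); \node[left] at (0,0) {$o$};
\node at (0.4,0.85) {$x$}; \node at (0.4,-0.85) {$x'$};
\end{tikzpicture}
\caption{A switch. Thick lines stand for sets of parallel edges.}
\label{fig:switch}
\end{figure}

\begin{table}[htb]
\centering
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{l|c|l||l|l}
edges & number & list & tight pattern & loose pattern\\ \hline
$x=ov_1$ & $1$ & $A\cup B\cup\{*\}$ & & \\
$v_1v_2$ & $|A|$ & $A\cup B\cup\{*,p\}$ & $(A\setminus\{a\})\cup\{p\}$ & $A$\\
pendant at $v_2$ & $|B|+1$ & $B\cup\{*,p\}$ & $B\cup\{*\}$ & $B\cup\{*\}$\\
$v_2v_3$ & $1$ & $A\cup B\cup\{*,p\}$ & $a$ & $p$\\
pendant at $v_3$ & $|A|+|B|$ & $A\cup B\cup\{*\}$ & $(A\setminus\{a\})\cup B\cup\{*\}$ & $A\cup B$\\
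$v_3v_4$ & $1$ & $A\cup B\cup\{*,p\}$ & $p$ & $*$\\
$v_4v_5$ & $1$ & $\{*,p\}$ & $*$ & $p$\\
$v_5v_6$ & $1$ & $\{*,p\}$ & $p$ & $*$\\
$v_6v_7$ & $1$ & $\{*,p,q\}$ & $*$ & $p$\\
pendant at $v_7$ & $1$ & $\{*,q\}$ & $q$ & $*$
\end{tabular}
\medskip
\caption{The first half of a switch, and two ways to color it. Here $a\in A$.}
\label{tab:switch}
\end{table}

\begin{lemma}\label{lem:switch}
Give the inputs $x,x'$ of a switch distinct colors $\alpha,\alpha'$ from their lists.
\begin{enumerate}[\rm(i)]
\item This always extends to a coloring of the switch with its middle edge deleted.
\item It extends to a coloring of the whole switch if and only if $\alpha\notin A$ or $\alpha'\notin A'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the last two columns of Table~\ref{tab:switch}. In both, each row receives the right number of colors from its list, and no color is repeated at any of $v_2,\dots,v_7$. It remains to consider $v_1$.

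The tight pattern is compatible with every $\alpha$: take $a=\alpha$ if $\alpha\in A$, and any $a\in A$ otherwise. It leaves $p$ unused at $v_7$. The loose pattern is compatible with $\alpha$ whenever $\alpha\notin A$, and it leaves $q$ unused at $v_7$. The same statements hold for the second half, with $p$ and $q$ exchanged.

Using the tight pattern on both halves gives (i). If $\alpha'\notin A'$, use the tight pattern on the first half and the loose pattern on the second. Then $p$ is unused at both $v_7$ and $v_7'$, and we give it to the middle edge. The case $\alpha\notin A$ is symmetric. For the converse in (ii), fix a coloring of the whole switch that extends $\alpha,\alpha'$.

\step{st:force}{If $\alpha\in A$, then the middle edge has color $p$.}

The $|A|$ edges between $v_1$ and $v_2$ have distinct colors, all different from $\alpha$. So one of them has a color in $B\cup\{*,p\}$. This set has $|B|+2$ members, and the other $|B|+1$ must appear on the pendant edges at $v_2$. Hence the color of $v_2v_3$ is in $A$. It follows that $v_2v_3$ and the $|A|+|B|$ pendant edges at $v_3$ use up all of $A\cup B\cup\{*\}$, and so $v_3v_4$ has color $p$. Consequently $v_4v_5$ has color $*$, and $v_5v_6$ has color $p$. Now $v_6v_7$ and the pendant edge at $v_7$ both take colors in $\{*,q\}$, which leaves only $p$ for the middle edge. Thus (\ref{st:force}) holds.

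\medskip
By symmetry, if $\alpha'\in A'$ then the middle edge has color $q$. So $\alpha\in A$ and $\alpha'\in A'$ cannot both hold.
\end{proof}

\section{Flowers}\label{sec:flowers}

Fix an interval instance, with notation as in Section~\ref{sec:intervals}, and put $b_0=b_{n+1}=0$. For $0\le t\le n$, let $d_t$ be the number of intervals among $I_1,I_1',\dots,I_m,I_m'$ whose least element is $t+1$. Take pairwise disjoint sets of colors $C_0,\dots,C_n$ with
\[
|C_t|=d_t+3+b_t-b_{t+1}.
\]
Since capacities are at most two, each $C_t$ is non-empty. Write $U_t=C_t\cup\dots\cup C_n$. For an interval $I=\{s+1,\dots,t\}\subseteq[n]$, put
\[
A(I)=U_s\setminus U_t,\qquad B(I)=U_t.
\]
These two sets are non-empty and disjoint. Let $K$ consist of $U_0$ and $2m+1$ further colors $*,p_1,q_1,\dots,p_m,q_m$.

The \emph{flower} of the instance is the list system $\cS=(\Gamma,K,\Lambda)$ consisting of the following.
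\begin{itemize}
\item For each $i\in[m]$, a switch with parameters $(A(I_i),B(I_i);A(I_i'),B(I_i'))$ and private colors $p_i,q_i$. These switches share the vertex $o$ and are otherwise vertex-disjoint.
\item For each $t\in\{0,\dots,n\}$, three pendant edges at $o$ with list $U_t\cup\{*\}$.
\item One more pendant edge $e^*$ at $o$, with list $\{*\}$.
\end{itemize}
The inputs $x,x'$ of the $i$th switch \emph{represent} $I_i,I_i'$, respectively.

Every edge in $\delta(o)\setminus\{e^*\}$ has list $U_s\cup\{*\}$ for a unique $s$, which we call its \emph{level}. The input representing an interval $I$ has level $\min I-1$, so exactly $d_s+3$ edges have level $s$. Let $N_t$ be the number of edges of level at least $t$. Summing the sizes of $C_t,\dots,C_n$, we obtain
\begin{equation}\tag{$\ast$}\label{eq:count}
|U_t|=N_t+b_t\qquad(0\le t\le n).
\end{equation}

\begin{lemma}\label{lem:flower}
The flower has a coloring if and only if the interval instance has a solution. In any case, the flower with its middle edges deleted has a coloring.
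\end{lemma}

\begin{proof}
Suppose that the flower has a coloring. The edge $e^*$ has color $*$, and so each edge of level $s$ has a color in $U_s$. By Lemma~\ref{lem:switch}, from each pair we can choose an interval $I$ whose input has a color outside $A(I)$, and hence in $U_{\max I}$. Let $t\in[n]$. The $N_t$ edges of level at least $t$ have colors in $U_t$. So do the inputs representing the chosen intervals that contain $t$, and these have level less than $t$. All of these edges are incident with $o$. By \eqref{eq:count}, at most $b_t$ chosen intervals contain $t$, and so we have a solution.

For the other statements we need the following.

\step{st:greedy}{Let $\mathcal J$ be a subfamily of the $2m$ intervals such that each $t\in[n]$ belongs to at most $b_t$ members of $\mathcal J$. Then the edges in $\delta(o)$ can be given distinct colors from their lists so that, for each $I\in\mathcal J$, the input representing $I$ has a color in $B(I)$.}

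Give $e^*$ the color $*$. If an edge represents some $I\in\mathcal J$, define its \emph{demand} to be $\max I$. The demand of every other edge in $\delta(o)\setminus\{e^*\}$ is its level. For $0\le t\le n$, the number of edges of demand at least $t$ is $N_t$ plus the number of members of $\mathcal J$ containing $t$. By \eqref{eq:count}, this is at most $|U_t|$. Now color the edges in non-increasing order of demand. When we reach an edge of demand $t$, fewer than $|U_t|$ colors of $U_0$ have been used, so we can give it an unused color from $U_t$. Thus (\ref{st:greedy}) holds.

\medskip
If the instance has a solution, apply (\ref{st:greedy}) to the chosen intervals, and extend the coloring to each switch by Lemma~\ref{lem:switch}(ii). The extensions do not interfere, because the switches meet only in $o$. For the last assertion, apply (\ref{st:greedy}) with $\mathcal J=\emptyset$ and use Lemma~\ref{lem:switch}(i).
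\end{proof}

Next we check the parity conditions.

\begin{lemma}\label{lem:signing}
The flower has a signing.
\end{lemma}

\begin{proof}
The color $*$ is free, and no other color is. For a vertex $v$ of $\Gamma$, let $h(v)$ be its distance from $o$, taken modulo two. Thus $h(v_j)=h(v_j')=j$ in every switch, and $h$ takes different values on the ends of every edge that is not a middle edge. In a switch, call $v_1,\dots,v_7$ and the other ends of the pendant edges at them \emph{unprimed}. Call the remaining vertices of the switch, except $o$, \emph{primed}.

For $c\in U_0$, let $\pi_c$ be the restriction of $h$ to $V(\Gamma_c)$. If $p,q$ are the private colors of a switch, then $\Gamma_p$ and $\Gamma_q$ lie in that switch and avoid $o$. We define, on their respective vertex sets,
\[
\pi_p(v)=\begin{cases}h(v)+1&\text{if $v$ is unprimed,}\\ h(v)&\text{if $v$ is primed,}\end{cases}
\qquad
\pi_q(v)=\begin{cases}h(v)&\text{if $v$ is unprimed,}\\ h(v)+1&\text{if $v$ is primed.}\end{cases}
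\]

\step{st:central}{Conditions {\rm(S1)} and {\rm(S2)} hold for every $c\in U_0$.}

No middle edge belongs to $\Gamma_c$, so (S1) holds. Consider the first half of a switch. By Table~\ref{tab:switch}, the list of every edge at $v_1$ or $v_3$ meets $U_0$ in the same set $A\cup B$. The lists of the edges at $v_5,v_6,v_7$ are disjoint from $U_0$. The second half is similar, and a vertex of degree one is never a border. Hence every $c$-border is $o$, or one of the vertices $v_2,v_4,v_2',v_4'$ of a switch. Since $h$ vanishes at all of these, (\ref{st:central}) holds.

\step{st:private}{Conditions {\rm(S1)} and {\rm(S2)} hold for every private color.}

By symmetry it is enough to consider the color $p$ of a switch. The multigraph $\Gamma_p$ consists of the path
\[
v_1,\ v_2,\ v_3,\ v_4,\ v_5,\ v_6,\ v_7,\ v_7',\ v_6'
\]
(with all the parallel edges between $v_1$ and $v_2$), and the pendant edges at $v_2$ and $v_7'$. Along this path $\pi_p$ takes the values $0,1,0,1,0,1,0,1,0$, and (S1) follows. The $p$-borders are $v_1,v_3,v_7$ and $v_6'$, where $\pi_p$ vanishes. Thus (\ref{st:private}) holds.

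\medskip
It remains to verify (S3), and there are four kinds of pairs to consider.
\begin{itemize}
\item Two colors in $U_0$ are nested. Indeed, every list meets $U_0$ in the empty set or in one of the sets $U_t$, and these sets form a chain.
\item If $c,c'$ are private colors of different switches, then $\Gamma_c$ and $\Gamma_{c'}$ have no common vertex.
\item If $p,q$ are the private colors of one switch, then $\pi_p$ and $\pi_q$ differ wherever both are defined.
\item Let $c\in U_0$, and let $p,q$ be the private colors of a switch. The primed vertices of $\Gamma_p$ are $v_6'$, $v_7'$ and the other end of the pendant edge at $v_7'$. None of these is in $\Gamma_c$. So every common vertex $v$ of $\Gamma_c$ and $\Gamma_p$ is unprimed, and $\pi_p(v)=\pi_c(v)+1$. The pair $c,q$ is symmetric.\qedhere
\end{itemize}
\end{proof}

\section{Lengthening the holes}\label{sec:long}

Lemmas~\ref{lem:palette}--\ref{lem:signing} already imply Theorem~\ref{thm:main}, since every cycle of $\Gamma$ has length $15$. In this section we obtain the additional properties in Theorem~\ref{thm:strong}.

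Let $\cS=(\Gamma,K,\Lambda)$ be a flower, and let $\ell\ge1$ be odd. A \emph{bundle} is the set of all edges between two consecutive vertices of a rim. The edges of a bundle have a common list $Z$, and their number $r$ satisfies $1\le r<|Z|$. Replace each bundle, with ends $u,v$ say, by a path of length $\ell$ from $u$ to $v$ with new interior vertices. Give the edges of this path multiplicities
\[
r,\ |Z|-r,\ r,\ \dots,\ |Z|-r,\ r
\]
in order, and give all of them the list $Z$. We call the result a \emph{chain}, and its $\ell$ classes of parallel edges \emph{links}. Pendant edges are left as they are. Let $\cS^\ell=(\Gamma^\ell,K,\Lambda^\ell)$ be the resulting list system. Every cycle of $\Gamma^\ell$ goes once around a lengthened rim; so it passes through $o$ and has length $15\ell$.

\begin{lemma}\label{lem:longcolor}
Let $G=G(\cS^\ell)$ and $k=|K|$. Then $\omega(G)=k$ and $\chi(G)\le k+1$. Moreover, $\chi(G)=k$ if and only if $\cS$ has a coloring.
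\end{lemma}

\begin{proof}
In a coloring of $\cS^\ell$, two consecutive links of a chain with list $Z$ use each color of $Z$ exactly once. Hence the first and last links use the same set of colors. Giving this set to the original bundle, for every chain, we get a coloring of $\cS$.

In the other direction, suppose that a bundle with list $Z$ has been colored with a set $S$ of $r$ colors, not necessarily from $Z$. We may color the odd-numbered links of its chain with $S$, and the even-numbered links with $|Z|-r$ colors from $Z\setminus S$. Call this \emph{lifting}. Lifting turns colorings of $\cS$ into colorings of $\cS^\ell$. Since $K$ is a clique, Lemma~\ref{lem:palette} now gives the last assertion.

By Lemma~\ref{lem:flower}, we can color all edges of $\cS$ other than the middle edges. The middle edges have no common ends, so we can give all of them one new color, not in $K$. Lift this coloring, and color each vertex of $K$ with itself. This shows that $\chi(G)\le k+1$.

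\step{st:local}{For every vertex $v$ of $\Gamma^\ell$, the edges in $\delta(v)$ can be given distinct colors from their lists.}

For $v=o$ this follows from Lemma~\ref{lem:flower}, and for vertices of degree one it is clear. Every other vertex lies in a single lengthened switch. By Lemma~\ref{lem:switch}, a switch on its own has a coloring: give one input the color $*$, and the other input any other color from its list. Lifting this coloring gives (\ref{st:local}).

\medskip
Let $W$ be a clique of $G$, and put $F=W\setminus K$. Since $\Gamma^\ell$ has no cycle of length three, $F\subseteq\delta(v)$ for some $v$. By (\ref{st:local}), the lists of the edges in $F$ contain at least $|F|$ colors in total, and none of these colors is in $W$. Hence $|W|\le k$, and so $\omega(G)=k$.
\end{proof}

\begin{lemma}\label{lem:longholes}
Every hole of $G(\cS^\ell)$ has odd length, at least $\ell$ and at most $15\ell$.
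\end{lemma}

\begin{proof}
Take a signing of $\cS$, as given by Lemma~\ref{lem:signing}. For each chain and each color $c\ne *$ in its list, extend $\pi_c$ so that it alternates along the chain. This is possible by (S1), because $\ell$ is odd. The borders and the nested pairs of colors are the same as before, so (S1) and (S2) hold. A new vertex lies in both $\Gamma^\ell_c$ and $\Gamma^\ell_{c'}$ only if both colors are in the list of its chain. If $c,c'$ are not nested, then $\pi_c$ and $\pi_{c'}$ differ at the ends of that chain, and hence all along it. So (S3) holds, and $\cS^\ell$ has a signing.

Let $H$ be a hole, and apply Lemma~\ref{lem:holes}. If $H\cap K=\emptyset$, then $|H|=15\ell$, which is odd. Otherwise $|H|$ is odd, and for some $c\ne *$ there is a path $P$ of $\Gamma_c^\ell$, of length $|H|-3$ or $|H|-4$, between two distinct borders. Every border is an original rim vertex. So $P$ uses no pendant edge, and it traverses completely each chain that it enters. It traverses at least one chain. If $c$ is private, then $\Gamma^\ell_c$ includes only eight chains. If $c\in U_0$, then $\Gamma^\ell_c$ includes at most the first four chains of each half of a switch, and $P$ passes through $o$ at most once. In both cases $P$ traverses at most eight chains, and therefore $\ell\le|H|\le8\ell+4\le15\ell$.
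\end{proof}

\section{Completing the proof}\label{sec:end}

We can now prove Theorem~\ref{thm:strong}, which is repeated here for convenience.

\begin{theorem}
Fix an odd integer $\ell\ge1$. Given a 3-CNF formula $\Phi$ with $M$ clauses, one can construct in polynomial time an integer $k=O(M)$ and a graph $G$ with $O(M^2)$ vertices such that:
\begin{enumerate}[\rm(a)]
\item $\omega(G)=k$; moreover $\chi(G)=k$ if $\Phi$ is satisfiable, and $\chi(G)=k+1$ otherwise;
\item every hole of $G$ has odd length, at least $\ell$ and at most $15\ell$;
\item there are two cliques of $G$ whose union meets every hole, and $G$ has a tree decomposition in which each bag is a union of three cliques.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:intervals} to $\Phi$, and let $\cS=(\Gamma,K,\Lambda)$ be the flower of the resulting instance. Put $G=G(\cS^\ell)$ and $k=|K|$. By \eqref{eq:count}, we have $|U_0|=2m+3(n+1)$, and so $k=4m+3n+4=O(M)$. Each of the $m$ lengthened switches has $O(\ell k)$ edges, and there are $3n+4$ other edges. Hence $G$ has $O(M^2)$ vertices, and it can be written down in polynomial time.

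Statement (a) follows from Lemmas~\ref{lem:intervals}, \ref{lem:flower} and~\ref{lem:longcolor}, and statement (b) is Lemma~\ref{lem:longholes}.

For (c), note that $\delta(v)$ is a clique of $G$ for every vertex $v$ of $\Gamma^\ell$. A hole disjoint from $K$ is the edge set of a cycle of $\Gamma^\ell$, and every such cycle passes through $o$. So $K\cup\delta(o)$ meets every hole. Since $\Gamma^\ell$ has no cycle avoiding $o$, there is a tree $T$ on $V(\Gamma^\ell)\setminus\{o\}$ in which any two vertices that are adjacent in $\Gamma^\ell$ are adjacent. Give each node $v$ of $T$ the bag $K\cup\delta(o)\cup\delta(v)$. Any two adjacent vertices of $G$ lie in a common bag. The vertices in $K\cup\delta(o)$ lie in every bag. Every other vertex of $G$ is an edge $uv$ of $\Gamma^\ell$, and lies only in the bags of the adjacent nodes $u$ and $v$. This is the required tree decomposition.
\end{proof}

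\begin{proof}[Proof of Theorem~\ref{thm:main}]
The problem is in NP, since a $k$-coloring can be checked in polynomial time. By parts (a) and (b) of Theorem~\ref{thm:strong}, 3-SAT reduces to it in polynomial time.
\end{proof}

\begin{thebibliography}{99}

\bibitem{five} T.~Abrishami, B.~Alecu, M.~Chudnovsky, S.~Hajebi, S.~Spirkl and K.~Vu\v{s}kovi\'c, Induced subgraphs and tree decompositions V. One neighbor in a hole, \emph{J. Graph Theory} 105 (2024).

\bibitem{one} T.~Abrishami, M.~Chudnovsky and K.~Vu\v{s}kovi\'c, Induced subgraphs and tree decompositions I. Even-hole-free graphs of bounded degree, \emph{J. Combin. Theory Ser. B} 157 (2022), 144--175.

\bibitem{pan} K.~Cameron, S.~Chaplick and C.~T. Ho\`ang, On the structure of (pan, even hole)-free graphs, \emph{J. Graph Theory} 87 (2018), 108--129.

\bibitem{cap} K.~Cameron, M.~V.~G. da Silva, S.~Huang and K.~Vu\v{s}kovi\'c, Structure and algorithms for (cap, even hole)-free graphs, \emph{Discrete Math.} 341 (2018), 463--473.

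\bibitem{fifteen} M.~Chudnovsky, P.~Gartland, S.~Hajebi, D.~Lokshtanov and S.~Spirkl, Induced subgraphs and tree decompositions XV. Even-hole-free graphs with bounded clique number have logarithmic treewidth, arXiv:2402.14211.

\bibitem{treealpha} M.~Chudnovsky, P.~Gartland, S.~Hajebi, D.~Lokshtanov and S.~Spirkl, Tree independence number IV. Even-hole-free graphs, \emph{Proc. SODA 2025}.

\bibitem{bisimplicial} M.~Chudnovsky and P.~Seymour, Even-hole-free graphs still have bisimplicial vertices, \emph{J. Combin. Theory Ser. B} 161 (2023), 331--381.

\bibitem{cckv1} M.~Conforti, G.~Cornu\'ejols, A.~Kapoor and K.~Vu\v{s}kovi\'c, Even-hole-free graphs, Part I: Decomposition theorem, \emph{J. Graph Theory} 39 (2002), 6--49.

\bibitem{cckv2} M.~Conforti, G.~Cornu\'ejols, A.~Kapoor and K.~Vu\v{s}kovi\'c, Even-hole-free graphs, Part II: Recognition algorithm, \emph{J. Graph Theory} 40 (2002), 238--266.

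\bibitem{dms} C.~Dallard, M.~Milani\v{c} and K.~\v{S}torgel, Treewidth versus clique number. II. Tree-independence number, \emph{J. Combin. Theory Ser. B} 164 (2024), 404--442.

\bibitem{circular} M.~R. Garey, D.~S. Johnson, G.~L. Miller and C.~H. Papadimitriou, The complexity of coloring circular arcs and chords, \emph{SIAM J. Algebraic Discrete Methods} 1 (1980), 216--227.

\bibitem{ipz} R.~Impagliazzo, R.~Paturi and F.~Zane, Which problems have strongly exponential complexity?, \emph{J. Comput. System Sci.} 63 (2001), 512--530.

\bibitem{diamond} T.~Kloks, H.~M\"uller and K.~Vu\v{s}kovi\'c, Even-hole-free graphs that do not contain diamonds: a structure theorem and its consequences, \emph{J. Combin. Theory Ser. B} 99 (2009), 733--800.

\bibitem{rings} F.~Maffray, I.~Penev and K.~Vu\v{s}kovi\'c, Coloring rings, \emph{J. Graph Theory} 96 (2021), 642--683.

\bibitem{ms} O.~Marcotte and P.~D. Seymour, Extending an edge-coloring, \emph{J. Graph Theory} 14 (1990), 565--573.

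\bibitem{marxcycles} D.~Marx, List edge multicoloring in graphs with few cycles, \emph{Inform. Process. Lett.} 89 (2004), 85--90.

\bibitem{marxplanar} D.~Marx, NP-completeness of list coloring and precoloring extension on the edges of planar graphs, \emph{J. Graph Theory} 49 (2005), 313--324.

\bibitem{nh} K.~Nakajima and S.~L. Hakimi, Complexity results for scheduling tasks with discrete starting times, \emph{J. Algorithms} 3 (1982), 344--361.

\bibitem{thetawheel} M.~Radovanovi\'c, N.~Trotignon and K.~Vu\v{s}kovi\'c, The (theta, wheel)-free graphs, Part III: Cliques, stable sets and coloring, \emph{J. Combin. Theory Ser. B} 143 (2020), 185--218.

\bibitem{layered} N.~L.~D. Sintiari and N.~Trotignon, (Theta, triangle)-free and (even hole, $K_4$)-free graphs. Part 1: Layered wheels, \emph{J. Graph Theory} 97 (2021), 475--509.

\bibitem{survey} K.~Vu\v{s}kovi\'c, Even-hole-free graphs: a survey, \emph{Appl. Anal. Discrete Math.} 4 (2010), 219--240.

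\end{thebibliography}

\end{document}
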